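\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Psym}{P^{\mathrm{Sym}}}
\newcommand{\Pbip}{P^{\mathrm{Bip}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Sandpile groups of dense random graphs}
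\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a connected graphon with values bounded away from $1$ and degrees bounded away from $0$. Let $h(W)$ be the largest ratio between the measure of an independent set of $W$ and the measure of its neighborhood. We prove that the Sylow $p$-subgroup of the sandpile group of the random graph $G(n,W)$ has a limiting distribution if and only if $p>h(W)$. The limit is the one found by Wood for Erd\H{o}s--R\'enyi graphs, unless $p=2$ and $W$ is bipartite. For $p<h(W)$ the rank grows linearly, and we find the constant.

We also control all the primes above $h(W)$ simultaneously. If $h(W)<2$, then the sandpile group is cyclic with limiting probability $\prod_{i\geq1}\zeta(2i+1)^{-1}\approx0.7935$ when $W$ is not bipartite, and with three quarters of this probability when $W$ is bipartite. The second constant, about $0.5951$, explains an experimental observation of Koplewitz.

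The surjective moments of these groups can diverge, and we do not use them. The proof rests on a unique continuation principle for harmonic functions modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a simple graph on $V=[n]$ with adjacency matrix $(a_{ij})$. Its Laplacian $L$ has diagonal entries $\deg(i)$ and off-diagonal entries $-a_{ij}$. For a nonempty set $U\subseteq V$, let $L_U$ be the matrix obtained by deleting the rows and columns in $U$. When $\Gamma$ is connected, the cokernel of $L_{\{u\}}$ is a finite abelian group that does not depend on $u$. This is the \emph{sandpile group} $S_\Gamma$. We write $(S_\Gamma)_p$ for its Sylow $p$-subgroup. Every random graph in this paper is connected with probability tending to $1$.

The sandpile groups of Erd\H{o}s--R\'enyi graphs are governed by the following distribution on finite abelian $p$-groups:
\[
\Psym_p(G)=\frac{|\{\text{perfect symmetric bilinear pairings }G\times G\to\mathbb{C}^\times\}|}{|G|\,|\Aut(G)|}\prod_{i\geq0}(1-p^{-2i-1}).
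\]

\begin{theorem}[Wood \cite{Wood}, Nguyen and Wood \cite{NW25}]\label{thm:ER}
For fixed $0<q<1$, the group $(S_{G(n,q)})_p$ converges in distribution to $\Psym_p$. Moreover,
\[
\lim_{n\to\infty}\PP[S_{G(n,1/2)}\text{ is cyclic}]=\prod_{i\geq1}\zeta(2i+1)^{-1}.
\]
\end{theorem}

Other dense random graphs can behave differently. Let $G_\alpha(n,q)$ be the random bipartite graph with parts of sizes $n$ and $\lceil\alpha n\rceil$ and edge probability $q$, where $0<\alpha\leq1$ and $0<q<1$. Koplewitz \cite{Kop} showed that the $p$-rank of its sandpile group is unbounded when $\alpha\leq1/p$. The other side of this threshold was treated by Singhal.

\begin{theorem}[Singhal \cite{Singhal}]\label{thm:Singhal}
If $p$ is odd and $\alpha>1/p$, then $(S_{G_\alpha(n,q)})_p$ converges in distribution to $\Psym_p$.
\end{theorem}

For $p=2$ and $\alpha>1/2$, Fulman, Kaplan, Singhal and Warnaar \cite{FKSW} conjectured that the limit is
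\[
\Pbip(G)=\tfrac12\,|G/2G|\,\Psym_2(G).
\]
For $\alpha>1/2$, Koplewitz's experiments suggested that the whole group is cyclic with limiting probability close to $0.60$. This is a question about infinitely many primes, so it cannot be answered one Sylow subgroup at a time.

These results raise two general questions. Which dense random graphs obey Wood's law? And how often is the sandpile group of such a graph cyclic? We answer them in terms of one invariant of the limiting graphon.

A \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$. The random graph $G(n,W)$ is formed by giving the vertices independent uniform labels $x_i\in[0,1]$, and then including each edge $ij$ independently with probability $W(x_i,x_j)$. Let $\mu$ be Lebesgue measure. The graphon is \emph{connected} if $\int_{A\times A^c}W>0$ whenever $0<\mu(A)<1$. A set $I$ is \emph{independent} if $W=0$ almost everywhere on $I\times I$, and $W$ is \emph{bipartite} if $[0,1]$ is a union of two independent sets. Put $N(I)=\{y:\int_IW(x,y)\,dx>0\}$, and define
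\[
h(W)=\sup_I\frac{\mu(I)}{\mu(N(I))},
\qquad
\Delta_p(W)=\sup_I\Big(\frac{\mu(I)}{p}-\mu(N(I))\Big).
\]
Both suprema run over independent sets, and null sets contribute $0$. Let
\[
\nu_p=\begin{cases}\Pbip&\text{if $p=2$ and $W$ is bipartite},\\ \Psym_p&\text{otherwise}.\end{cases}
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $W$ be a connected graphon, and suppose there is $\delta>0$ such that $W\leq1-\delta$ and $\int_0^1W(x,y)\,dy\geq\delta$ for all $x$. Write $S=S_{G(n,W)}$ and $h=h(W)$.
\begin{enumerate}
\item Let $\cP$ be a finite set of primes greater than $h$, and let $G_p$ be a finite abelian $p$-group for each $p\in\cP$. Then
\[
\lim_{n\to\infty}\PP[S_p\cong G_p\text{ for all }p\in\cP]=\prod_{p\in\cP}\nu_p(G_p).
\]
If we also require $S_p$ to be cyclic for every prime $p>h$ outside $\cP$, then the limit is multiplied by $\prod_{p>h,\,p\notin\cP}\nu_p(\mathrm{cyclic})$.
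\item If $p\leq h$, then $\liminf_{n\to\infty}\PP[\rank(S_p)\geq n^{1/3}]\geq\frac12$. In particular, $S_p$ has no limiting distribution on finite groups.
\item For every prime $p$, we have $\rank(S_p)/n\to\Delta_p(W)$ in probability.
\end{enumerate}
\end{theorem}

Put $c_p=\prod_{i\geq1}(1-p^{-2i-1})$. Under $\Psym_p$, the ranks $0$ and $1$ have probabilities $(1-\frac1p)c_p$ and $\frac1pc_p$; see \cite[Corollary 9.4]{Wood}. So $\Psym_p(\mathrm{cyclic})=c_p$ and $\Pbip(\mathrm{cyclic})=\frac34c_2$. This gives the following.

\begin{corollary}\label{cor:cyclic}
For $W$ as in Theorem~\ref{thm:main},
\[
\lim_{n\to\infty}\PP[S_{G(n,W)}\text{ is cyclic}]=
\begin{cases}
\prod_{i\geq1}\zeta(2i+1)^{-1}&\text{if $h(W)<2$ and $W$ is not bipartite},\\[2pt]
\frac34\prod_{i\geq1}\zeta(2i+1)^{-1}&\text{if $h(W)<2$ and $W$ is bipartite},\\[2pt]
0&\text{if $h(W)>2$}.
\end{cases}
\]
\end{corollary}

We do not determine this limit in the boundary case $h(W)=2$.

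\subsection{Random graph model}

We prove part (1) for a larger class of graphs, in which only the variances of the edges matter. We refer to \cite{Lovasz} for the cut distance.

\begin{definition}\label{def:model}
A \emph{dense model with profile $W$} is a sequence of random graphs $\Gamma_n$ on $[n]$, for infinitely many $n$, with independent edges whose variances $\sigma_{ij}=\operatorname{Var}(a_{ij})$ satisfy the following conditions.
\begin{enumerate}
\item There is $\delta>0$ such that $\sum_j\sigma_{ij}\geq\delta n$ for all $n$ and $i$.
\item The matrices $(\sigma_{ij})$ converge in cut distance to the connected graphon $W$.
\item If $W$ is bipartite and $h(W)<2$, then there is a nonrandom partition $V=V_1\sqcup V_2$ such that every edge of $\Gamma_n$ joins $V_1$ to $V_2$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:model}
Part (1) of Theorem~\ref{thm:main} holds for $S=S_{\Gamma_n}$ in every dense model with profile $W$. Moreover, for every prime $p$ and $\theta>0$, we have $\rank(S_p)\leq(\Delta_p(W)+\theta)n$ with probability tending to $1$.
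\end{theorem}

The graph $G_\alpha(n,q)$ is a dense model whose profile is bipartite with $h=1/\alpha$. So Theorem~\ref{thm:model} contains Theorems~\ref{thm:ER} and~\ref{thm:Singhal}, as well as the conjecture of \cite{FKSW} at $p=2$. It also identifies Koplewitz's constant.

\begin{corollary}
For $\frac12<\alpha\leq1$ and $0<q<1$,
\[
\lim_{n\to\infty}\PP[S_{G_\alpha(n,q)}\text{ is cyclic}]=\frac34\prod_{i\geq1}\zeta(2i+1)^{-1}\approx0.5951.
\]
\end{corollary}

Here are two more examples, with $0<q<1$ fixed. Start from any graph of minimum degree at least $(\frac12+\delta)n$ and keep each edge with probability $q$. Or start from any graph at all and change the status of each pair with probability $q$. In both cases every subsequence has a further subsequence which is a dense model with a non-bipartite profile and $h<1$. So the sandpile group is cyclic with limiting probability $0.7935\ldots$, whatever the starting graphs are.

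\subsection{Previous results}

Clancy, Kaplan, Leake, Payne and Wood \cite{CKLPW} obtained $\Psym_p$ from Haar-random symmetric matrices. Wood's theorem was extended to regular graphs by M\'esz\'aros \cite{Mes}, who found a different law at $p=2$ for even degree. It was extended to sparse Erd\H{o}s--R\'enyi graphs by Jung, Lee and Yu \cite{JLY}. Singhal \cite{Singhal} computed the moments in the bipartite case after discarding a rare event, and obtained the distribution of the $2$-rank as well. For matrices without symmetry, prescribed zeros and inhomogeneous entries are studied in \cite{KLY,JKLY,LP}.

Several of our tools come from earlier work. Reshuffling the neighbors of two vertices, and following a list of dangerous primes through an exposure process, are ideas of Nguyen and Wood \cite{NW22,NW25}. Lvov \cite{Lvov1,Lvov2} and Shen \cite{Shen} proved universality without moments by comparing each new row or corner of a matrix with a uniform one, and Section~\ref{sec:small} is in the same spirit. We also use the decoupling argument of Costello, Tao and Vu \cite{CTV} and an inequality of Hal\'asz \cite{Halasz}.

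The new ingredients are in Sections~\ref{sec:linear}--\ref{sec:level}. They are a description of large kernels by independent sets, a unique continuation principle, and a bootstrap for level sets. The bootstrap takes the place of the inverse Littlewood--Offord theory used in \cite{NW25}.

\section{Strategy}

The cokernel of a symmetric matrix is randomized by adding a few random rows and columns, provided that its kernel vectors are spread out. A Laplacian has no independent rows. We obtain them by identifying vertices and then splitting them apart again. Most of the work goes into showing that kernel vectors are spread out, for all primes $p>h(W)$ at once.

Fix a dense model with profile $W$, write $h=h(W)$ and $\Gamma=\Gamma_n$, and let $n$ be large. The letters $c,C$ denote positive constants that may depend on the model and on previously chosen constants, but not on $n$. They are independent of $p$ unless $p$ has been fixed in advance. We write $M[A,B]$ for the submatrix with rows $A$ and columns $B$. The symbols $\ker_pM$ and $\rank_pM$ refer to the reduction modulo $p$, and $\corank_pM=\dim\ker_pM$. Finally, $\ee(x)=e^{2\pi ix}$.

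\subsection{The host graph}

For $\epsilon>0$, let $H$ be the graph of pairs $ij$ with $\sigma_{ij}\geq\epsilon$. For these pairs, $\epsilon\leq\PP[a_{ij}=1]\leq1-\epsilon$. Let $e_H(A,B)$ be the number of $(i,j)\in A\times B$ with $ij\in H$. The next lemma is proved by compactness in Section~\ref{sec:lemmas}.

\begin{lemma}\label{lem:host}
There are $\gamma,\kappa\in(0,1)$ such that the following hold for all small $\epsilon$ and large $n$.
\begin{enumerate}
\item $H$ has minimum degree at least $\gamma n$, and $e_H(A,A^c)\geq\gamma|A||A^c|$ for every set $A$ of vertices. The same is true after deleting one or two vertices. If $W$ is not bipartite, it is also true for the bipartite double covers of these graphs.
\item If $I\neq\emptyset$ and $N$ are disjoint and $e_H(I,V\setminus N)\leq\kappa n|I|$, then $|N|\geq|I|/p+\kappa n$ for every prime $p>h$.
\item Given $p$ and $\theta>0$, suppose $\epsilon$ and $\theta'>0$ are small enough. If $I\neq\emptyset$ and $N$ are disjoint and $e_H(I,V\setminus N)\leq\theta'n|I|$, then $|I|/p-|N|\leq(\Delta_p(W)+\theta)n$.
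\end{enumerate}
\end{lemma}

We fix such an $\epsilon$. By (1) and a union bound over cuts, $\Gamma$ is connected with probability at least $1-e^{-cn}$. In that case each $L_U$ is positive definite, so Hadamard's inequality gives
\begin{equation}\label{eq:det}
1\leq\det L_U\leq n^n.
\end{equation}
In particular, $\det L_U$ has at most $n\log_2n$ prime factors.

\subsection{Splitting a pair of vertices}

Call distinct vertices $u,v$ a \emph{good pair}, and $v$ a \emph{partner} of $u$, if they have at least $\gamma^2n/5$ common neighbors in $H$. By inclusion--exclusion, any $\lceil2/\gamma\rceil$ vertices contain a good pair. By counting paths of length two, every vertex has at least $\gamma^2n/2$ partners.

For a good pair, let $X_{uv}$ be the set of common $H$-neighbors $w$ with $a_{uw}+a_{vw}=1$. Let $\cG_{uv}$ be the $\sigma$-field that records everything about $\Gamma$ except, for each $w\in X_{uv}$, which of $u$ and $v$ is adjacent to $w$. It has two useful properties.
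\begin{itemize}
\item The set $X_{uv}$ and all entries $L_{ij}$ with $i,j\notin\{u,v\}$ are $\cG_{uv}$-measurable. This includes the diagonal entries.
\item Given $\cG_{uv}$, the variables $a_{vw}$ with $w\in X_{uv}$ are independent Bernoulli variables with parameters in $[\epsilon^2,1-\epsilon^2]$. The other $a_{vw}$ are determined.
\end{itemize}
For $f\in\F_p^V$ define
\[
\rho_{uv}(f)=\max_{b\in\F_p}\PP\Big[\sum_wa_{vw}f(w)=b\ \Big|\ \cG_{uv}\Big].
\]

\subsection{Harmonic vectors}

We call $f\in\F_p^V$ \emph{$s$-harmonic} if $Lf$ has at most $s$ nonzero entries. Elements of $\ker_pL_U$ are always extended by zero to $V$, so they are $|U|$-harmonic. Let $\dd$ be the vector of degrees of $\Gamma$.

The first step shows that a kernel of linear dimension must come from a nearly independent set with a small neighborhood.

\begin{proposition}\label{prop:linear}
Fix $0<\theta<1$. With probability at least $1-e^{-cn}$, the following holds for all primes $p$ and all nonempty $U$. If $\corank_pL_U\geq\theta n$, then there are disjoint sets $I\neq\emptyset$ and $N$ with
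\[
e_H(I,V\setminus N)\leq\theta n|I|
\qquad\text{and}\qquad
\corank_pL_U\leq\frac{|I|}{p}-|N|+|U|+\theta n.
\]
\end{proposition}

For $p>h$ this makes all the relevant coranks $o(n)$. We deduce that a harmonic vector cannot nearly vanish on a prescribed set of linear size.

\begin{proposition}[Unique continuation]\label{prop:UC}
For each $0<\beta<1$ there are $\eta,c>0$ with the following property. Let $T_0$ be a set of at most two vertices, and let $X\subseteq V\setminus T_0$ be a random set determined by the edges meeting $T_0$. With probability at least $1-e^{-cn}$, either $|X|<\beta n$ or both of the following hold.
\begin{enumerate}
\item For every prime $p>h$, each nonzero $n^{3/4}$-harmonic $f\in\F_p^V$ that vanishes on $T_0$ has at least $\eta n$ nonzero entries in $X$.
\item If $h<2$ and $W$ is not bipartite, then each $g\in\F_2^V$ for which $Lg-\dd$ has at most $n^{3/4}$ nonzero entries has at least $\eta n$ zeros in $X$.
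\end{enumerate}
\end{proposition}

For very large primes we need an anti-concentration bound strong enough to beat the $n\log_2n$ primes allowed by \eqref{eq:det}.

\begin{proposition}\label{prop:conc}
With probability tending to $1$, for all primes $p>h$, all good pairs $u,v$ and all nonzero $f\in\ker_pL_{\{u,v\}}$, we have
\[
\rho_{uv}(f)\leq C\big(p^{-1}+n^{-6/5}\big).
\]
\end{proposition}

\subsection{Small and large primes}

From these facts we will obtain the following two statements about $S=S_\Gamma$.

\begin{proposition}\label{prop:small}
Let $\cP$ be a finite set of primes greater than $h$, and let $\ell\geq1$. Then $(S/p^\ell S)_{p\in\cP}$ converges in distribution to $(G_p/p^\ell G_p)_{p\in\cP}$, where the $G_p$ are independent with laws $\nu_p$.
\end{proposition}

\begin{proposition}\label{prop:large}
For $D>\max(h,2)$, we have
\[
\limsup_{n\to\infty}\PP[S_p\text{ is not cyclic for some }p>D]\leq CD^{-1/2},
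\]
where $C$ does not depend on $D$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:model} assuming Propositions~\ref{prop:linear}, \ref{prop:small} and~\ref{prop:large}]
If $p^{\ell-1}G_p=0$, then $S_p\cong G_p$ exactly when $S/p^\ell S\cong G_p$. Whether $S_p$ is cyclic can also be read from $S/p^\ell S$. So Proposition~\ref{prop:small} gives the first limit. It also gives the second limit if cyclicity is imposed only for $p\leq D$. Now let $D\to\infty$ and use Proposition~\ref{prop:large}. The bound on the rank follows from Proposition~\ref{prop:linear} with $|U|=1$, together with Lemma~\ref{lem:host}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:model}]
Condition on the labels. Almost surely, the graphs $G(n,W)$ for large $n$ form a dense model with profile $W(1-W)$. Indeed, the row sums are controlled by Hoeffding's inequality, and convergence in cut distance follows from the sampling lemma \cite[Lemma 10.16]{Lovasz}. If $W$ is bipartite, the labels provide the bipartition. The profile has the same zero set as $W$, and hence the same $h$ and $\Delta_p$. This proves (1) and the upper bound in (3).

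For the lower bounds, let $I$ be an independent set of positive measure. After removing a null set, $I$ is disjoint from $N(I)$. Let $Y$ be the set of vertices with label in $N(I)$. Let $Z$ be the set of vertices with label in $I$ and degree divisible by $p$. Modulo $p$, the columns of $L$ indexed by $Z$ are almost surely supported on the rows in $Y$. Therefore
\[
\rank(S_p)=\corank_pL-1\geq|Z|-|Y|-1.
\]
Given the labels, the vertices labeled in $I$ have independent degrees, each within $e^{-cn}$ of uniform modulo $p$. So $|Z|-|Y|$ is within $o(1)$ in total variation of a sum of $n$ independent copies of a variable that equals $1$ with probability $\mu(I)/p$, equals $-1$ with probability $\mu(N(I))$, and is $0$ otherwise. The law of large numbers completes the proof of (3).

If $p\leq h$, then by Lemma~\ref{lem:attained} we can choose $I$ so that this variable has nonnegative mean. The central limit theorem then gives (2).
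\end{proof}

\section{Kernels of linear dimension}\label{sec:linear}

In this section we prove Proposition~\ref{prop:linear}. We will repeatedly use the following observation. Suppose the right kernel of a matrix surjects onto the coordinates in a set $B$. Then each column in $B$ is a combination of the columns outside $B$, so deleting these columns preserves the rank. The same holds for the left kernel and rows, and the two deletions can be made together.

\begin{lemma}\label{lem:rigid}
For each prime $p$, the following holds with probability at least $1-e^{-n}$. If $A,B,R,R'\subseteq V$ satisfy $A\cap(B\cup R\cup R')=B\cap R'=\emptyset$ and
\[
\rank_pL[R\cup A,R'\cup B]=\rank_pL[R,R'],
\]
then $e_H(A,B)<n^{3/2}$.
\end{lemma}

\begin{proof}
By the equality of ranks, there is a matrix $Y$ with $L[R,B]=L[R,R']Y$ modulo $p$, and any such $Y$ satisfies $L[A,B]=L[A,R']Y$. So $L[A,B]$ is determined by $L[R,R'\cup B]$ and $L[A,R']$. No off-diagonal entry of these two blocks corresponds to a pair between $A$ and $B$.

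Fix the four sets and a candidate for the degree sequence, and reveal all pairs other than those between $A$ and $B$. At most one outcome for the remaining pairs is consistent with the equality of ranks and these degrees. It has probability at most $(1-\epsilon)^{e_H(A,B)}$. Now sum over at most $16^nn^n$ choices.
\end{proof}

The next lemma is the source of the factor $1/p$. A similar exposure of the diagonal appears in \cite{Kop}.

\begin{lemma}\label{lem:diagonal}
Fix $\zeta>0$. If $e_H(I,I)\leq7\zeta n^2$, then for each prime $p$,
\[
\PP\Big[\corank_pL[I,I]>\frac{|I|}{p}+\Big(\frac{14}{\gamma}+1\Big)\zeta n\Big]\leq e^{-cn}.
\]
\end{lemma}

\begin{proof}
Condition on the edges inside $I$. The diagonal entries of $L[I,I]$ are then independent. All but $14\zeta n/\gamma$ vertices of $I$ have at least $\gamma n/2$ $H$-neighbors outside $I$. By Lemma~\ref{lem:halasz}, the degree of such a vertex takes any given value modulo $p$ with probability at most $1/p+O(n^{-1/2})$.

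Add the indices of $I$ one at a time. At each step the corank of the principal submatrix rises by at most one. It rises only if the rank is unchanged, and this happens for at most one value of the new diagonal entry modulo $p$. The result follows from the Azuma--Hoeffding inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Choose $\zeta>0$ with $14\zeta\leq\theta^2$ and $(7+14/\gamma)\zeta\leq\theta/2$. Apply Szemer\'edi's regularity lemma to $H$. It gives a partition $V=Y_0\sqcup Y_1\sqcup\dots\sqcup Y_k$ with $1/\zeta\leq k\leq C$, $|Y_0|\leq\zeta n$ and $|Y_1|=\dots=|Y_k|=m$, in which all but $\zeta k^2$ pairs of parts are $\zeta$-regular. Call two distinct parts among $Y_1,\dots,Y_k$ \emph{linked} if they form a regular pair of density at least $2\zeta$. The edges that do not join linked parts contribute at most $7\zeta n^2$ to $e_H(V,V)$. Put $s=\lceil\zeta m\rceil$. Subsets of size $s$ in two linked parts span at least $\zeta^3m^2\geq n^{3/2}$ edges of $H$.

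We may assume that $\Gamma$ is connected. If $\corank_pL_U\geq\theta n$, then $p^{\theta n}\leq n^n$ by \eqref{eq:det}, so only polynomially many primes are relevant. We may therefore assume that Lemma~\ref{lem:rigid} holds for all of them. We may likewise assume the bound of Lemma~\ref{lem:diagonal} for all of them and for every union $I$ of parts with $e_H(I,I)\leq7\zeta n^2$.

Suppose $K=\ker_pL_U$ has dimension at least $\theta n$. Start with the subspace of $K$ vanishing on $Y_0$, and discard $Y_0$. While there is a remaining part on which the restriction of the current subspace has dimension less than $3\zeta m$, discard that part and pass to the subspace vanishing on it. Let $I$ be the union of the parts that survive, and let $K'$ be the final subspace. Then $K'$ is the right kernel of $M=L[V\setminus U,I\setminus U]$, and
\[
\dim K'\geq\dim K-4\zeta n\geq\theta n/2.
\]
In particular $|I|\geq\theta n/2$. The restriction of $K'$ to each part of $I$ has dimension at least $3\zeta m\geq2s$.

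No two parts of $I$ are linked. Otherwise we could choose sets $A$ and $B$ of size $s$, one in each part, such that $K'$ surjects onto $\F_p^{A\cup B}$. Deleting the rows and columns in $A\cup B$ would preserve the rank of the symmetric matrix $L_U$. This contradicts Lemma~\ref{lem:rigid} with $R=R'=V\setminus(U\cup A\cup B)$.

Let $N$ be the union of the parts linked to some part of $I$. Then $N$ is disjoint from $I$, and
\[
e_H(I,V\setminus N)\leq7\zeta n^2\leq\theta n|I|.
\]

Let $K^\circ$ be the left kernel of $M$. We claim that its restriction to each part of $N$ has dimension less than $s$. If not, choose a set $A$ of size $s$ in that part onto which $K^\circ$ surjects. Choose a set $B$ of size $s$, in a linked part of $I$, onto which $K'$ surjects. Deleting the rows $A$ and the columns $B$ preserves the rank of $M$. This contradicts Lemma~\ref{lem:rigid} with $R=V\setminus(U\cup A)$ and $R'=I\setminus(U\cup B)$.

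So the vectors of $K^\circ$ that vanish on $N$ form a subspace of codimension at most $ks\leq2\zeta n$. Equivalently, deleting the rows in $N\setminus U$ lowers the rank of $M$ by at least $|N\setminus U|-2\zeta n$. The remaining matrix contains $L[I\setminus U,I\setminus U]$. Hence
\begin{align*}
\dim K'&\leq\corank_pL[I\setminus U,I\setminus U]-|N\setminus U|+2\zeta n\\
&\leq\corank_pL[I,I]-|N|+|U|+2\zeta n.
\end{align*}
Lemma~\ref{lem:diagonal} now gives $\dim K\leq|I|/p-|N|+|U|+(7+14/\gamma)\zeta n$.
\end{proof}

\begin{corollary}\label{cor:linear}
Fix $\eta>0$. With probability at least $1-e^{-cn}$, we have $\corank_pL_U\leq\eta n$ for all primes $p>h$ and all $U$ with $1\leq|U|\leq\kappa n/2$.
\end{corollary}

\begin{proof}
Take $\theta=\min(\eta,\kappa/2)$ in Proposition~\ref{prop:linear}. If the corank exceeded $\theta n$, then by Lemma~\ref{lem:host}(2) it would be at most $-\kappa n+|U|+\theta n\leq0$.
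\end{proof}

\section{Unique continuation}\label{sec:UC}

In this section we prove Proposition~\ref{prop:UC} and use it to improve Corollary~\ref{cor:linear} for small $U$. The main point is that if a harmonic vector is nearly constant on many neighbors of $z$, then its value at $z$ is forced.

\begin{lemma}\label{lem:step}
For each $0<\lambda\leq\kappa/4$ there are $\eta,c>0$ with the following property. Let $Y$ be a set of $\lceil\lambda n\rceil$ $H$-neighbors of a vertex $z$. Let $\mathcal{B}(z,Y)$ be the event that there are a prime $p>h$, a vector $f\in\F_p^V$ and scalars $b,\omega\in\F_p$ such that
\begin{itemize}
\item $Lf-\omega\dd$ has at most $n^{3/4}$ nonzero entries;
\item $f=b$ at all but at most $\eta n$ vertices of $Y$;
\item $f(z)\neq b-\omega$.
\end{itemize}
Let $\mathcal{R}$ be the event in Corollary~\ref{cor:linear} for this $\eta$. Then $\PP[\mathcal{B}(z,Y)\cap\mathcal{R}]\leq e^{-cn}$. This remains true after conditioning on any set of pairs that contains no pair between $z$ and $Y$.
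\end{lemma}

\begin{proof}
Since $L$ kills constants, we may take $b=0$. Fix the support $T$ of $Lf-\omega\dd$ and the set $Y'=\{y\in Y\setminus T:f(y)=0\}$. There are $\exp(O(\sqrt\eta\,n))$ choices for $(T,Y')$, and $m=|Y'|\geq(\lambda-2\eta)n$. Put $U=T\cup Y'\cup\{z\}$, so that $|U|\leq\kappa n/2$.

Regard $\omega$ and the $f(w)$ with $w\notin Y'$ as unknowns. Let $A_0$ be the matrix of the equations $(Lf-\omega\dd)(i)=0$ for $i\notin U$. It does not involve the pairs between $z$ and $Y'$. It consists of $L_U$ and at most $|T|+2$ further columns. So on $\mathcal{R}$ we have $\corank_pA_0\leq r:=\lfloor2\eta n\rfloor$ for all $p>h$.

Reveal all pairs except those between $z$ and $Y'$. Then reveal the $a_{iz}$ with $i\in Y'$ one at a time, each time appending the equation at $i$. This equation is
\[
a_{iz}\big(f(z)+\omega\big)+\sum_{j\neq z}a_{ij}\big(f(j)+\omega\big)=0.
\]
A given $(f,\omega)$ with $f(z)+\omega\neq0$ satisfies it for at most one value of $a_{iz}$. We apply Lemma~\ref{lem:watch} with $\rho=1-\epsilon$, taking for $B$ the single row $f(z)+\omega$. It bounds the probability for our fixed $(T,Y')$ by $n^2\binom{m}{2r}(1-\epsilon)^{m-2r}$. The total is at most
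\[
\exp\big(O(\sqrt\eta\,n)\big)(1-\epsilon)^{(\lambda-6\eta)n},
\]
which is exponentially small when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:UC}]
Take $\lambda=\min(\gamma\beta/2,\kappa/4)$, and let $\eta<1/2$ be given by Lemma~\ref{lem:step}. Condition on the edges meeting $T_0$, and suppose $|X|\geq\beta n$. Let $H'=H-T_0$ and $V'=V\setminus T_0$.

By Lemma~\ref{lem:host}(1), we can list $V'\setminus X$ as $z_1,z_2,\dots$ so that $z_i$ has at least $\gamma\beta n$ $H'$-neighbors in $X\cup\{z_1,\dots,z_{i-1}\}$. Choose a set $Y_i$ of $\lceil\lambda n\rceil$ of them. Also choose, for every $z\in V'$, a set $Y_z$ of $\lceil\lambda n\rceil$ $H'$-neighbors of $z$. By Lemma~\ref{lem:step} and Corollary~\ref{cor:linear}, with overall probability at least $1-e^{-cn}$ none of the events $\mathcal{B}(z_i,Y_i)$ and $\mathcal{B}(z,Y_z)$ occurs.

Suppose that $f$ is $n^{3/4}$-harmonic and has fewer than $\eta n$ nonzero entries in $X$. Taking $b=\omega=0$, we find by induction that $f(z_i)=0$ for all $i$. So $f$ has fewer than $\eta n$ nonzero entries in $V'$. Using the sets $Y_z$, we conclude that $f$ vanishes on $V'$. This proves (1).

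For (2), we run the same argument in the double cover of $H'$. Its vertex set is $V'\times\F_2$, and $(z,s)$ is adjacent to $(y,s+1)$ when $zy\in H'$. List the vertices outside $X\times\{0\}$ as before, and exclude the corresponding events $\mathcal{B}(z,Y)$. Suppose $g$ has fewer than $\eta n$ zeros in $X$, and put $F(v,s)=g(v)+s$. Then $F=1$ at all but $\eta n$ points of $X\times\{0\}$.

If $F=1$ at all but $\eta n$ points of the set $Y\times\{s+1\}$ chosen for $(z,s)$, then $g=s$ at all but $\eta n$ points of $Y$. Taking $\omega=1$, we get $g(z)=s+1$, that is, $F(z,s)=1$. By induction, $F=1$ at all but $\eta n$ points of $V'\times\F_2$. This is impossible, because $F=1$ at exactly half of them.
\end{proof}

Put $\beta=\epsilon^2\gamma^2/10$, and from now on let $\eta$ be the corresponding constant in Proposition~\ref{prop:UC}. Let $\cU$ be the event that all of the following hold.
\begin{itemize}
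\item $\Gamma$ is connected.
\item For every good pair $u,v$, we have $|X_{uv}|\geq\beta n$, and conclusions (1) and (2) hold with $T_0=\{u,v\}$ and $X=X_{uv}$.
\item For every vertex $u$, conclusion (1) holds with $T_0=\emptyset$ and $X$ the set of partners of $u$.
\end{itemize}
By the Chernoff bound and Proposition~\ref{prop:UC}, $\PP[\cU]\geq1-e^{-cn}$.

\begin{lemma}\label{lem:corank}
Let $n^{1/5}\leq s\leq n^{3/5}$. With probability at least $1-e^{-s}$, we have $\corank_pL_T\leq s^{2/3}$ for all primes $p>h$ and all $T$ with $1\leq|T|\leq2s$.
\end{lemma}

\begin{proof}
Put $b=\lfloor s^{2/3}/2\rfloor$. For a set $A$ of size $b$, let $X(A)$ be the set of vertices outside $A$ with at least $\gamma b/2$ $H$-neighbors in $A$. The minimum degree of $H$ gives $|X(A)|\geq\gamma n/3$. There are only $e^{o(n)}$ sets $A$. So, at a cost of $e^{-cn}$, we may assume that $\Gamma$ is connected and that no nonzero $n^{3/4}$-harmonic vector modulo a prime $p>h$ vanishes on any $X(A)$.

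Suppose $K=\ker_pL_T$ has dimension greater than $2b$. Choose $A$ of size $b$ such that $K$ surjects onto $\F_p^A$. The coordinates in $X(A)$ span the dual of $K$. So there is $B\subseteq X(A)$ of size $b$ such that $K$ surjects onto $\F_p^J$, where $J=A\cup B$. Then $\rank_pL_{T\cup J}=\rank_pL_T$. This has two consequences. First, $\corank_pL_{T\cup J}=\dim K-2b>0$, so $p$ divides $\det L_{T\cup J}$. Second, $L[J,J]$ is determined modulo $p$ by $L_{T\cup J}$ and $L[J,V\setminus(T\cup J)]$.

Fix $T$, $A$ and $B$, and reveal all pairs that are not inside $J$. This determines the last two matrices. By \eqref{eq:det} there are at most $n\log_2n$ candidates for $p$, and each allows at most one outcome for the pairs inside $J$. Since $e_H(A,B)\geq\gamma b^2/2$, the total probability is at most
\[
n^{2s+2b+3}(1-\epsilon)^{\gamma b^2/2}\leq\exp(-cs^{4/3}).\qedhere
\]
\end{proof}

\section{Level sets}\label{sec:level}

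In this section we prove Proposition~\ref{prop:conc}. Suppose $\cU$ holds, $p>h$, and $u,v$ is a good pair. Let $f\in\F_p^V$ be nonzero and $n^{3/4}$-harmonic, with $f(u)=f(v)=0$. Then $f$ has at least $\eta n$ nonzero entries in $X_{uv}$. By Lemma~\ref{lem:halasz}, there is a constant $C_0$ such that
\begin{equation}\label{eq:halasz}
\rho_{uv}(f)\leq C_0\big(p^{-1}+mn^{-3/2}\big)\quad\text{if $f$ takes no value more than $m$ times}.
\end{equation}
Thus small level sets give anti-concentration. Conversely, a large level set imposes many extra equations on $f$, so anti-concentration gives small level sets. Two rounds of this exchange will be enough.

\begin{lemma}\label{lem:level}
Let $(m,\rho)$ be $(\lfloor n^{3/5}\rfloor,n^{-1/2})$ or $(\lfloor n^{3/10}\rfloor,n^{-9/10})$. Let $\cE$ be the event that $\rho_{uv}(f)\leq3C_0\rho$ for all primes $p\geq1/\rho$, all good pairs $u,v$, and all nonzero $2m$-harmonic $f\in\F_p^V$ with $f(u)=f(v)=0$. Suppose $\PP[\cE^c]\leq\exp(-m\log^2n)$.

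Then with probability at least $1-2e^{-m}$, no nonconstant $m^{2/3}$-harmonic vector modulo a prime $p\geq1/\rho$ takes one value $2m$ or more times.
\end{lemma}

\begin{proof}
Suppose $f$ is such a vector. Choose a set $T$ of size $\lfloor m^{2/3}\rfloor$ containing the support of $Lf$. Choose a set $U$ of size $m$, disjoint from $T$, on which $f$ is constant. After subtracting this constant, $f$ is nonzero and vanishes on $U$.

Fix $T$ and $U$, and put $m'=m-\lceil2/\gamma\rceil$. We can list $U$ as $v_1,\dots,v_m$ so that, for each $t\leq m'$, the vertex $v_t$ has a partner $u_t\in\{v_{t+1},\dots,v_m\}$. Let
\[
A_0=L[V\setminus(T\cup U),V\setminus U],\qquad x_t=L[\{v_t\},V\setminus U].
\]
Let $A_t$ be $A_0$ with the rows $x_1,\dots,x_t$ appended, and let $\cF_t$ be the $\sigma$-field generated by $A_t$. The existence of $f$ implies $\ker_pA_{m'}\neq0$. The matrix $A_0$ consists of $L_{T\cup U}$ and $|T|$ further columns. So on the event of Lemma~\ref{lem:corank} with $s=m$, we have $\corank_pA_0\leq r:=\lfloor2m^{2/3}\rfloor$.

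The rows and columns of $A_{t-1}$ avoid $u_t$ and $v_t$, so $\cF_{t-1}\subseteq\cG_{u_tv_t}$. Let $g$ be a nonzero element of $\ker_pA_{t-1}$, where $p\geq1/\rho$, and extend it by zero on $U$. Then $g$ is $2m$-harmonic, so $\rho_{u_tv_t}(g)\leq3C_0\rho$ on $\cE$. Conditioning first on $\cG_{u_tv_t}$, we obtain
\[
\PP[x_t\cdot g=0\mid\cF_{t-1}]\leq3C_0\rho+\PP[\cE^c\mid\cF_{t-1}].
\]
Let $\cE_t$ be the event $\PP[\cE^c\mid\cF_t]\leq\rho$. By Markov's inequality, $\PP[\cE_t^c]\leq\PP[\cE^c]/\rho$. Apply Lemma~\ref{lem:watch} with $B$ the identity matrix. The probability that some $p\geq1/\rho$ has $\corank_pA_0\leq r$ and $\ker_pA_{m'}\neq0$ is at most
\[
n^22^m\big((3C_0+1)\rho\big)^{m'-2r}+m\,\PP[\cE^c]/\rho.
\]
There are at most $n^{m^{2/3}}(en/m)^m$ choices for $(T,U)$. Summing over them gives at most
\[
n^{O(m^{2/3})}\Big(\frac{C\rho n}{m}\Big)^m+n^{2m+2}\,\PP[\cE^c].
\]
Since $\rho n/m\leq2n^{-1/10}$, this is at most $e^{-m}$. The failure probability of Lemma~\ref{lem:corank} contributes another $e^{-m}$.
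\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
By \eqref{eq:halasz} with $m=n$, the event $\cU$ implies the event $\cE$ for the first choice of $(m,\rho)$. So, outside an event of probability $O(\exp(-n^{3/5}))$, the event $\cU$ holds and every nonconstant $2n^{3/10}$-harmonic vector modulo a prime $p\geq n^{1/2}$ has level sets of size at most $2n^{3/5}$.

By \eqref{eq:halasz}, this implies the event $\cE$ for the second choice of $(m,\rho)$, with the required probability. So, with probability tending to $1$, every nonconstant $2$-harmonic vector modulo a prime $p\geq n^{9/10}$ has level sets of size at most $2n^{3/10}$.

A nonzero $f\in\ker_pL_{\{u,v\}}$ is nonconstant and $2$-harmonic. Apply \eqref{eq:halasz} with $m=n$ if $p<n^{1/2}$, with $m=2n^{3/5}$ if $n^{1/2}\leq p<n^{9/10}$, and with $m=2n^{3/10}$ if $p\geq n^{9/10}$.
\end{proof}

\section{Small primes}\label{sec:small}

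In this section we prove Proposition~\ref{prop:small}. Fix $\cP$ and $\ell$, and write $R_p=\Z/p^\ell\Z$. We say that we are in the \emph{even case} if $p=2$ and $W$ is bipartite.

\subsection{Uniform borders}

Let $M$ be a symmetric matrix over $R_p$. A \emph{border} of $M$ is a matrix
\[
M'=\begin{bmatrix}M&x\\x^T&b\end{bmatrix}.
\]
In the even case, every matrix comes with a chosen \emph{characteristic vector} $\chi$. This means that $M\chi\equiv\diag M\pmod2$, or equivalently that $y^TMy\equiv y^TM\chi\pmod 2$ for all $y$. A border is then called \emph{admissible} if $(\chi,0)$ is characteristic for $M'$, that is, if $b\equiv x\cdot\chi\pmod2$. We equip $M'$ with this vector. Outside the even case, every border is admissible. Let $\pi_j(M)$ be the distribution of the cokernel after adding $j$ successive uniformly random admissible borders.

Suppose that deleting the indices in a set $J$ leaves an invertible matrix $M^0$. Let $B$ be its inverse, padded with zeros, and put $f_i=e_i-BMe_i$ for $i\in J$. Replacing $e_i$ by $f_i$ for $i\in J$ turns $M$ into $M^0\oplus(M/M^0)$, where $M/M^0$ is the Schur complement. So $M$ and $M/M^0$ have the same cokernel. In the even case $\chi|_J$ is characteristic for $M/M^0$.

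The matrix $M'/M^0$ is the border of $M/M^0$ with entries
\begin{equation}\label{eq:schur}
y_i=x\cdot f_i\quad(i\in J),\qquad b'=b-x^TBx.
\end{equation}
When the coordinates of $x$ outside $J$ are fixed, the map $(x|_J,b)\mapsto(y,b')$ is a translation. It sends admissible borders to admissible borders, so it preserves the uniform distribution on them. By induction,
\begin{equation}\label{eq:invariance}
\pi_j(M)=\pi_j(M/M^0).
\end{equation}

We can always choose $J$ with $|J|=\corank_pM$, by taking the complement of a basis of the rows modulo $p$. We call such a $J$ a \emph{pivot set}. For a pivot set, $M/M^0\equiv0\pmod p$, and the $f_i$ reduce to a basis of $\ker_pM$.

\begin{lemma}\label{lem:borders}
Suppose $r=\corank_pM\leq k$. Then $\pi_k(M)$ is within $p^{r-k}$ in total variation of the law of the cokernel of a uniformly random symmetric matrix of size $k-r$ over $R_p$. In the even case, this matrix is conditioned to have even diagonal.
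\end{lemma}

\begin{proof}
By \eqref{eq:invariance}, we may assume that $M$ has size $r$ and vanishes modulo $p$. After $k$ borders we have the matrix $\left[\begin{smallmatrix}M&Y^T\\Y&Z\end{smallmatrix}\right]$. Here $Y$ is uniform, and $Z$ is uniform subject, in the even case, to $(\chi,0)$ being characteristic.

With probability at least $1-p^{r-k}$, the matrix $Y$ has rank $r$ modulo $p$. A change of basis in the last $k$ coordinates then makes $Y=\left[\begin{smallmatrix}I\\0\end{smallmatrix}\right]$ and preserves the description of $Z$. The leading $2r\times2r$ block is now invertible. Its Schur complement is the lower right block of $Z$ of size $k-r$, translated by a function of the other entries. In the even case both this block and the Schur complement have even diagonal, because the characteristic vector vanishes on their indices. So the Schur complement is uniform in the stated set.
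\end{proof}

\subsection{Splitting gives a uniform border}

For an integer matrix $M$, let $\pi_j(M)$ be the product over $p\in\cP$ of the distributions $\pi_j(M\bmod p^\ell)$. If $2\in\cP$ and $W$ is bipartite, let $\chi$ be the indicator vector of $V_2$. Then $L\chi\equiv\dd\pmod2$. In this case we only delete sets $T\subseteq V_1$, so that the restriction of $\chi$ is characteristic for $L_T$.

Let $\cU'$ be the intersection of $\cU$ with the event of Lemma~\ref{lem:corank} for $s=n^{1/5}$.

\begin{lemma}\label{lem:split}
Let $T$ contain a good pair $u,v$, with $|T|\leq2n^{1/5}$. On every atom of $\cG_{uv}$ that meets $\cU'$, and for every $j\geq0$, the distributions $\E[\pi_j(L_{T\setminus\{v\}})\mid\cG_{uv}]$ and $\pi_{j+1}(L_T)$ are within $\exp(-c\sqrt n)$ in total variation.
\end{lemma}

\begin{proof}
The matrix $L_T$ and the set $X=X_{uv}$ are constant on the atom. So are all the auxiliary vectors constructed below. To estimate their supports, we may therefore use a graph in the atom that satisfies $\cU'$.

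For each $p\in\cP$ choose a pivot set $J_p$ of $L_T$, so that $|J_p|\leq n^{2/15}$. Let $B_p$ and $f_{p,i}$ be as above, padded with zeros so that they are indexed by $V$. Put $x=(a_{vw})_{w\in V}$. The matrix $L_{T\setminus\{v\}}$ is an admissible border of $L_T$, and \eqref{eq:schur} becomes
\[
y_{p,i}=-x\cdot f_{p,i},\qquad b_p=\sum_wx_w-x^TB_px.
\]
By \eqref{eq:invariance}, it is enough to show that $(y_p,b_p)_{p\in\cP}$ is nearly uniform on the group of admissible borders. This group has order $\exp(O(n^{2/15}))$. So it suffices to show that each of its nontrivial characters has expectation at most $\exp(-c\sqrt n)$ in absolute value.

Every character has the form $\ee(\Phi(x))$, where
\[
\Phi(x)=\sum_{p\in\cP}\frac{-x\cdot F_p+t_pb_p}{p^\ell},
\]
$t_p\in R_p$, and $F_p$ is an $R_p$-linear combination of the $f_{p,i}$. We will use the following fact. An affine function of $x$ with values in $\frac1a\Z/\Z$, where $a=\prod_{p\in\cP} p^\ell$, has exponential sum at most $e^{-cn}$ if at least $\eta n/2$ of the random coordinates $x_w$ have a nonzero coefficient. Note also that contributions of different primes to a coefficient cannot cancel.

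\emph{Case 1: $2t_p\neq0$ for some $p$.} Choose $X_2\subseteq X\setminus(T\cup J_p)$ of size $\lceil\sqrt n\rceil$, and put $X_1=X\setminus X_2$. Let $x'$ be obtained from $x$ by resampling the coordinates in $X_2$, and put $\xi=x-x'$. By the Cauchy--Schwarz inequality,
\[
|\E\,\ee(\Phi(x))|^2\leq\E\,\big|\E_{X_1}\ee(\Phi(x)-\Phi(x'))\big|,
\]
where the inner expectation is over the coordinates in $X_1$. The difference $\Phi(x)-\Phi(x')$ is affine in these coordinates. The $p$-part of the coefficient of $x_w$ is $-2t_p(B_p\xi)_w/p^\ell$.

We have $\xi\neq0$ with probability at least $1-\exp(-c\sqrt n)$. In that case $B_p\xi$ is nonzero modulo $p$ and vanishes on $T$. Moreover $LB_p\xi$ is supported on $X_2\cup T\cup J_p$. By $\cU$, the vector $B_p\xi$ has at least $\eta n/2$ entries in $X_1$ that are nonzero modulo $p$. This gives the required bound.

\emph{Case 2: $2t_p=0$ for all $p$.} Now $t_p=0$ for odd $p$, and $t_2\in\{0,2^{\ell-1}\}$. Since $x_w^2=x_w$, the function $\Phi$ is affine modulo $1$. The $p$-part of the coefficient of $x_w$ is
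\[
\big(-F_p(w)+t_p(1-(B_p)_{ww})\big)/p^\ell.
\]
Suppose that $F_p\neq0$ and $t_p=0$ for some $p$, or that $2F_2\neq0$. For the prime in question, write $F_p=p^if$, where $f$ reduces to a nonzero element of $\ker_pL_T$. The coefficient is nonzero wherever $f$ is nonzero modulo $p$. By $\cU$ this happens at $\eta n$ or more points of $X$, and we are done.

The only remaining nontrivial possibility is that $t_2=2^{\ell-1}$ and $F_2=2^{\ell-1}f$ with $f\in\ker_2L_T$, and that all odd parts vanish. Then the coefficient of $x_w$ is $(1+g(w))/2$, where $g=f+\diag B_2\in\F_2^V$. On the indices outside $T\cup J_2$, the matrix $B_2$ is the inverse of $L_{T\cup J_2}$, so
\[
(B_2)_{ww}=\sum_{i,j}(B_2)_{wi}L_{ij}(B_2)_{jw}\equiv\sum_i(B_2)_{wi}\deg(i)\pmod2.
\]
Hence $Lg=\dd$ outside $T\cup J_2$. If $W$ is not bipartite, then by $\cU$ the vector $g$ has at least $\eta n$ zeros in $X$, and we are done.

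If $W$ is bipartite, then $g+\chi$ vanishes on $T$ and is $|T\cup J_2|$-harmonic. It equals $1+g$ on $X$, because $X\subseteq V_2$. So we are done unless $g=\chi$. In that case $f|_{J_2}=\chi|_{J_2}$, and the character is $(-1)^{b_2+y_2\cdot\chi|_{J_2}}$. This is trivial on the group of admissible borders.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Put $k=\lfloor n^{1/5}\rfloor$. Choose a vertex $u_0$ and distinct partners $u_1,\dots,u_k$ of $u_0$. If $2\in\cP$ and $W$ is bipartite, take $u_0\in V_1$; its partners then lie in $V_1$ as well. Let $M_j=L_{\{u_0,\dots,u_j\}}$.

Apply Lemma~\ref{lem:split} to the pair $u_0,u_j$. It shows that $\E\,\pi_{j-1}(M_{j-1})$ and $\E\,\pi_j(M_j)$ differ by at most $\exp(-c\sqrt n)+\PP[\cU'^c]$. The distribution of $(S/p^\ell S)_{p\in\cP}$ is $\E\,\pi_0(M_0)$. Summing over $j$, we see that it is within $o(1)$ of $\E\,\pi_k(M_k)$.

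On $\cU'$ we have $r_p:=\corank_pM_k\leq n^{2/15}$, so $k-r_p\to\infty$. Apply Lemmas~\ref{lem:borders} and~\ref{lem:haar}. Outside the even case, the $p$-factor of $\pi_k(M_k)$ tends to the reduction of $\Psym_p$, uniformly on $\cU'$. In the even case, it is close to the reduction of the measure $|G/2G|\Psym_2(G)$ restricted to groups whose rank has the parity of $k-r_2$. It remains to show that this parity is asymptotically uniform.

A symmetric matrix $M$ over $\F_2$ with characteristic vector $\chi$ satisfies $\rank M\equiv\chi^TM\chi\pmod2$. Indeed, $M$ is congruent to a direct sum of blocks $[0]$, $[1]$ and $\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$, and the claim holds for each of them. For $M_k$, the number $\chi^TM_k\chi=\chi^TL\chi$ counts the edges of $\Gamma$. (This parity law was found by Singhal \cite[Section 7]{Singhal}.) Therefore
\[
k-r_2\equiv n+1+|E(\Gamma)|\pmod2,
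\]
which is asymptotically uniform. Averaging over the two parities gives $\Pbip$.
\end{proof}

\section{Large primes}\label{sec:large}

In this section we prove Proposition~\ref{prop:large}. We use the following observation twice. If some $f\in\ker_pL_T$ has $f(z)\neq0$, then $\rank_pL_{T\cup\{z\}}=\rank_pL_T$. On $\cU$, a nonzero kernel vector supplies $\eta n$ such vertices $z$ among the partners of any given vertex. On the other hand, splitting off a fixed $z$ is unlikely to leave the rank unchanged.

\begin{lemma}\label{lem:divides}
For every good pair $u,v$ and every prime $p>\max(h,2)$,
\[
\PP[p\mid\det L_{\{u,v\}}]\leq C\big(p^{-1/2}+n^{-1/4}\big).
\]
\end{lemma}

\begin{proof}
Put $T=\{u,v\}$. By the observation and Markov's inequality,
\[
\PP[p\mid\det L_T]\leq\PP[\cU^c]+\eta^{-1}\max_z\PP[\rank_pL_{T\cup\{z\}}=\rank_pL_T],
\]
where $z\neq v$ runs over the partners of $u$. Fix $z$, and condition on an atom of $\cG_{uz}$ that meets $\cU'$. Let $J$ be a pivot set of $L_{T\cup\{z\}}$ modulo $p$. Let $B$ be the inverse of $L_{T\cup\{z\}\cup J}$ over $\F_p$, padded with zeros, and put $x=(a_{zw})_w$. If the two ranks are equal, then the Schur complement
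\[
Q(x)=\sum_wx_w-x^TBx
\]
vanishes.

Split $X_{uz}$ into $X_1$ and $X_2$, and define $x'$ and $\xi$, as in Case 1 of the proof of Lemma~\ref{lem:split}. By the Cauchy--Schwarz inequality,
\[
\PP[Q(x)=0]^2\leq\PP[Q(x)=Q(x')].
\]
The difference $Q(x)-Q(x')$ is affine in the coordinates in $X_1$, with coefficients $-2(B\xi)_w$. As before, at least $\eta n/2$ of these are nonzero unless $\xi=0$. By Lemma~\ref{lem:halasz}, the right side is at most $C(p^{-1}+n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Fix a vertex $u$. For a partner $v$ of $u$, let $\mathcal{A}_v$ be the event that some prime $p>D$ satisfies
\[
p\mid\det L_{\{u,v\}}\qquad\text{and}\qquad\rank_pL_{\{u,v\}}=\rank_pL_{\{u\}}.
\]
If $S_p$ is not cyclic, then $\corank_pL_{\{u\}}\geq2$, and so $\corank_pL_{\{u,v\}}\geq1$ for every $v$. By the observation, on $\cU$ the existence of such a $p>D$ implies that at least $\eta n$ of the events $\mathcal{A}_v$ occur. It therefore suffices to show that $\PP[\mathcal{A}_v]\leq CD^{-1/2}+o(1)$, uniformly in $v$.

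Condition on an atom of $\cG_{uv}$ that contains a connected graph satisfying the conclusion of Proposition~\ref{prop:conc}. The other atoms have total probability $o(1)$. On this atom, $\det L_{\{u,v\}}$ is a fixed nonzero integer. For each of its prime factors $p>D$, choose a nonzero $f\in\ker_pL_{\{u,v\}}$. Equality of the ranks puts the new column in the column space of $L_{\{u,v\}}$, which forces $\sum_wa_{vw}f(w)=0$. Hence
\[
\PP[\mathcal{A}_v\mid\cG_{uv}]\leq C\sum_{\substack{p>D\\p\mid\det L_{\{u,v\}}}}\big(p^{-1}+n^{-6/5}\big).
\]
By \eqref{eq:det} the sum has at most $n\log_2n$ terms. So the terms $n^{-6/5}$, and the terms $p^{-1}$ with $p>n^2$, contribute $o(1)$. By Lemma~\ref{lem:divides}, the expectation of the rest is at most
\[
C\sum_{D<p\leq n^2}\frac{p^{-1/2}+n^{-1/4}}{p}\leq CD^{-1/2}+o(1).\qedhere
\]
\end{proof}

\section{Lemmas}\label{sec:lemmas}

\subsection{Compactness}

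We use one fact throughout this subsection. Suppose that measurable sets $A_n,B_n\subseteq[0,1]$ satisfy $\int_{A_n\times B_n}W\to0$. Pass to a subsequence along which their indicators converge weakly in $L^2$ to $\phi$ and $\psi$. The integral operator with kernel $W$ is compact, so $\iint\phi(x)W(x,y)\psi(y)=0$. Hence
\begin{equation}\label{eq:weak}
W=0\text{ almost everywhere on }\{\phi>0\}\times\{\psi>0\}.
\end{equation}
If moreover $A_n\subseteq B_n$, then $\phi\leq\psi$. So $I=\{\phi>0\}$ is independent, and $N(I)\subseteq\{\psi=0\}$ up to a null set. It follows that
\begin{equation}\label{eq:weak2}
\mu(I)\geq\lim\mu(A_n),\qquad\mu(N(I))\leq\lim\mu(B_n^c).
\end{equation}
All our graphons have degrees at least $\delta$ almost everywhere. So $\mu(N(I))\geq\delta$ whenever $\mu(I)>0$, and $h(W)$ is finite.

\begin{lemma}\label{lem:attained}
If $h(W)>0$, then the supremum defining $h(W)$ is attained.
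\end{lemma}

\begin{proof}
Take a maximizing sequence $I_n$. Apply \eqref{eq:weak2} with $A_n=I_n$ and $B_n=N(I_n)^c$, and note that $\lim\mu(I_n)\geq\delta h(W)>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:host}]
Put $\sigma(A,B)=\sum_{i\in A,j\in B}\sigma_{ij}$. Since $e_H(A,B)\geq\sigma(A,B)-\epsilon|A||B|$, it suffices to prove the statements with $\sigma$ in place of $e_H$. Convergence in cut distance lets us identify sets of vertices with subsets of $[0,1]$ in such a way that $\sigma(A,B)/n^2=\int_{A\times B}W+o(1)$, uniformly in $A$ and $B$.

(1) The minimum degree is part of Definition~\ref{def:model}. If the bound on cuts fails, then along a subsequence there are nonempty sets $A_n$ with $|A_n|\leq n/2$ and $\sigma(A_n,A_n^c)=o(n|A_n|)$. Since $\sigma(A,A^c)\geq|A|(\delta n-|A|)$, we have $|A_n|\geq\delta n/2$ for large $n$. Apply \eqref{eq:weak} with $B_n=A_n^c$, so that $\psi=1-\phi$. Almost every point with $0<\phi<1$ would have degree zero. So $\phi$ is the indicator of a set that disconnects $W$, which is a contradiction. Deleting two vertices does not change the limit, so the same argument applies to those graphs.

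The argument also applies to the double covers, once we know that the double cover of a connected non-bipartite $W$ is connected. Suppose that $(A_0\times\{0\})\cup(A_1\times\{1\})$ disconnects it. Then $W$ vanishes on $A_0\times A_1^c$ and on $A_1\times A_0^c$. So neither $A_0\cap A_1$ nor $A_0^c\cap A_1^c$ has edges to its complement. As the cut is nontrivial, both sets are null. Then $A_0$ and $A_1$ form a bipartition of $W$, again a contradiction.

(2) and (3). Consider any sequence of disjoint sets $I_n\neq\emptyset$ and $N_n$ with $\sigma(I_n,V\setminus N_n)=o(n|I_n|)$. The row sums give $|N_n|\geq(\delta-o(1))n$. By \eqref{eq:weak2}, there are a subsequence and an independent set $I$ such that
\[
\lim\frac{|I_n|/p-|N_n|}{n}\leq\frac{\mu(I)}{p}-\max\big(\delta,\mu(N(I))\big).
\]
The right side is at most $\Delta_p(W)$, which gives (3). If $p>h$, it is at most $-(1-h/p)\delta<0$. Taking $p$ to be the least prime greater than $h$ gives (2).
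\end{proof}

\subsection{All primes at once}

The following is a form of the watch list argument of Nguyen and Wood \cite{NW22}.

\begin{lemma}\label{lem:watch}
Let $\cF_0\subseteq\dots\subseteq\cF_m$ be a filtration on a finite probability space. Let $A_t$ be $\cF_t$-measurable integer matrices with at most $n+1$ columns, where $A_t$ is obtained from $A_{t-1}$ by appending a row $x_t$. Let $B$ be a fixed integer matrix with the same number of columns. Assume that $n$ is large and that all rows have Euclidean norm at most $2n$.

Let $\mathcal{Q}$ be a set of primes containing all sufficiently large primes. Call $p\in\mathcal{Q}$ \emph{live at time $t$} if $\ker_pA_t\not\subseteq\ker_pB$. Let $\cE_t\in\cF_t$ be events such that, on $\cE_{t-1}$,
\[
\PP[x_t\cdot f=0\mid\cF_{t-1}]\leq\rho\qquad\text{for all }p\in\mathcal{Q}\text{ and }f\in\ker_pA_{t-1}\setminus\ker_pB.
\]
Let $r\leq m/2$ be a nonnegative integer. Then the probability that $\cE_0,\dots,\cE_{m-1}$ all hold and that some $p\in\mathcal{Q}$ with $\corank_pA_0\leq r$ is live at time $m$ is at most $n^2\binom{m}{2r}\rho^{m-2r}$.
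\end{lemma}

\begin{proof}
Fix $p_\infty\in\mathcal{Q}$ larger than $(2n)^{n+1}$. By Hadamard's inequality, ranks modulo $p_\infty$ agree with ranks over $\mathbb{Q}$ for all our matrices. Let $\tau$ be the first time at which $p_\infty$ is not live, with $\tau=\infty$ if there is none. If $p$ is live at time $\tau$, then
\[
\rank_pA_\tau<\rank_p\begin{bmatrix}A_\tau\\B\end{bmatrix}\leq\rank_{\mathbb{Q}}\begin{bmatrix}A_\tau\\B\end{bmatrix}=\rank_{\mathbb{Q}}A_\tau.
\]
So $p$ divides a fixed nonzero minor of $A_\tau$ of maximal size. Thus at most $n^2$ primes are live at time $\tau$.

Fix $j\leq n^2$. Put $p_t=p_\infty$ for $t<\tau$. For $t\geq\tau$, let $p_t$ be the $j$-th prime that is live at time $\tau$, if it exists. Call step $t$ a \emph{miss} if $\cE_{t-1}$ holds, $p_{t-1}$ is defined and live at time $t-1$, and $x_t$ vanishes on $\ker_{p_{t-1}}A_{t-1}$. Given $\cF_{t-1}$, a miss has probability at most $\rho$. So the probability of at least $m-2r$ misses is at most $\binom{m}{2r}\rho^{m-2r}$.

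Suppose the event in the statement occurs for a prime $p$. Then $p$ is live at all times. If $\tau\leq m$, choose $j$ so that $p_\tau=p$; otherwise take any $j$. Each step that is not a miss lowers the corank modulo $p_\infty$ or modulo $p$. Both coranks start at $r$ or less, since $\corank_{p_\infty}A_0\leq\corank_pA_0$. So there are at least $m-2r$ misses. Now sum over $j$.
\end{proof}

\subsection{Anti-concentration}

The next inequality is essentially due to Hal\'asz \cite{Halasz}; see \cite{FJLS} for a version over $\F_p$. We include the proof because our variables are biased.

\begin{lemma}\label{lem:halasz}
Let $\xi_1,\dots,\xi_k$ be independent Bernoulli variables with parameters in $[\epsilon^2,1-\epsilon^2]$. Let $f_1,\dots,f_k\in\F_p$ be nonzero, with no value repeated more than $m$ times. Then for each $b\in\F_p$,
\[
\PP\Big[\sum_i\xi_if_i=b\Big]\leq C\big(p^{-1}+mk^{-3/2}\big),
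\]
where $C$ depends only on $\epsilon$. If all the $f_i$ equal $1$, then the probability is at most $p^{-1}+Ck^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the distance to the nearest integer, and put $\psi(t)=\sum_i\|tf_i/p\|^2$. By Fourier inversion, the probability is at most $p^{-1}\sum_{t\in\F_p}e^{-c\psi(t)}$. If all $f_i=1$, comparing the terms with $t\neq0$ to a Gaussian integral gives the last claim.

In general, let $D_\lambda=\{t:\psi(t)\leq\lambda\}$ and $\phi(t)=\sum_i\ee(tf_i/p)$. On $D_{k/40}$ we have $\operatorname{Re}\phi\geq k-2\pi^2k/40>k/2$. Since $\sum_t|\phi(t)|^2\leq pkm$, it follows that $|D_{k/40}|\leq4pm/k$. Since $\sum_t\phi(t)=0$, we also have $D_{k/40}\neq\F_p$.

Let $1\leq\lambda\leq k/40$ and $j=\lfloor\sqrt{k/(40\lambda)}\rfloor$. The function $\sqrt\psi$ is subadditive, so the $j$-fold sumset of $D_\lambda$ lies in $D_{k/40}$. The Cauchy--Davenport theorem gives $j(|D_\lambda|-1)\leq|D_{k/40}|$, and hence
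\[
|D_\lambda|\leq1+Cpm\sqrt\lambda\,k^{-3/2}.
\]
The probability is at most $p^{-1}\sum_{1\leq\lambda\leq k/40}e^{-c(\lambda-1)}|D_\lambda|+Ce^{-ck}$, with the sum over integers $\lambda$. The result follows.
\end{proof}

\subsection{Haar-random matrices}

The law in the second part below, for odd rank, is the one that appears in M\'esz\'aros's theorem \cite{Mes}.

\begin{lemma}\label{lem:haar}
As $k\to\infty$, the cokernel of a Haar-random symmetric $k\times k$ matrix over $\Z_p$ converges in distribution to $\Psym_p$. Suppose instead that $p=2$, that the diagonal is conditioned to be even, and that $k$ has a fixed parity. Then the limit gives mass $|G/2G|\Psym_2(G)$ to each group $G$ with $\rank G\equiv k\pmod2$, and mass $0$ to the other groups.
\end{lemma}

\begin{proof}
The first statement is \cite[Theorem 2]{CKLPW}. For the second, condition on the reduction modulo $2$, and suppose it has corank $r$. In both ensembles, the Schur complement at a pivot set is twice a Haar-random symmetric $r\times r$ matrix. So the two cokernels have the same law given $r$, and we only need to compare the distributions of $r$.

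The reductions are uniform symmetric and uniform alternating matrices over $\F_2$. By the classical counts \cite{MacW} (see also \cite[Section 1]{NW25}), their coranks have limiting distributions
\[
2^{-r(r+1)/2}\,\frac{\prod_{i\geq0}(1-2^{-2i-1})}{\prod_{i=1}^r(1-2^{-i})}
\qquad\text{and}\qquad
2^{-r(r-1)/2}\,\frac{\prod_{i\geq0}(1-2^{-2i-1})}{\prod_{i=1}^r(1-2^{-i})}.
\]
The second is supported on $r\equiv k\pmod2$. There the ratio is $2^r=|G/2G|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CKLPW} J. Clancy, N. Kaplan, T. Leake, S. Payne and M. M. Wood, \emph{On a Cohen--Lenstra heuristic for Jacobians of random graphs}, J. Algebraic Combin. 42 (2015).

\bibitem{CTV} K. Costello, T. Tao and V. Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).

\bibitem{FJLS} A. Ferber, V. Jain, K. Luh and W. Samotij, \emph{On the counting problem in inverse Littlewood--Offord theory}, J. Lond. Math. Soc. 103 (2021).

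\bibitem{FKSW} J. Fulman, N. Kaplan, D. Singhal and S. O. Warnaar, \emph{Sandpile groups of random bipartite graphs and families of distributions with the same moments}, arXiv:2607.08607.

\bibitem{Halasz} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977).

\bibitem{JKLY} H. Jang, N. Kaplan, J. Lee and M. Yu, \emph{A mod $p$ determinant criterion for Cohen--Lenstra convergence of random $p$-adic matrices with prescribed zero patterns}, arXiv:2606.06993.

\bibitem{JLY} J. Jung, J. Lee and M. Yu, \emph{Sharp threshold for universality of cokernels of classical random matrix models over the $p$-adic integers}, arXiv:2603.12879.

\bibitem{KLY} D. Y. Kang, J. Lee and M. Yu, \emph{Random $p$-adic matrices with fixed zero entries and the Cohen--Lenstra distribution}, arXiv:2409.01226.

\bibitem{Kop} S. Koplewitz, \emph{Sandpile groups of random bipartite graphs}, Ann. Comb. 27 (2023); arXiv:1705.07519.

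\bibitem{LP} J. Lee and S. Park, \emph{Universality of the cokernels of random $p$-adic matrices with inhomogeneously balanced columns}, arXiv:2606.02180.

\bibitem{Lovasz} L. Lov\'asz, \emph{Large networks and graph limits}, Amer. Math. Soc. Colloq. Publ. 60, 2012.

\bibitem{Lvov1} N. Lvov, \emph{Universality results for random matrices over finite local rings}, arXiv:2601.10821.

\bibitem{Lvov2} N. Lvov, \emph{A dynamic point of view on universality for random matrices over finite local rings}, arXiv:2609.10894.

\bibitem{MacW} J. MacWilliams, \emph{Orthogonal matrices over finite fields}, Amer. Math. Monthly 76 (1969).

\bibitem{Mes} A. M\'esz\'aros, \emph{The distribution of sandpile groups of random regular graphs}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{NW22} H. H. Nguyen and M. M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. 228 (2022).

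\bibitem{NW25} H. H. Nguyen and M. M. Wood, \emph{Local and global universality of random matrix cokernels}, Math. Ann. 391 (2025); arXiv:2210.08526.

\bibitem{Shen} J. Shen, \emph{Quantative universality for cokernels of matrices with symmetries}, arXiv:2601.09704.

\bibitem{Singhal} D. Singhal, \emph{Distribution of sandpile groups of random bipartite graphs}, arXiv:2607.10056.

\bibitem{Wood} M. M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. 30 (2017).

\end{thebibliography}

\end{document}
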